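\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,enumitem}
\usepackage[margin=28mm]{geometry}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corx}[thmx]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb C}
\newcommand{\bD}{\mathbb D}
\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\oX}{\overline X}
\newcommand{\oY}{\overline Y}
\newcommand{\oS}{\overline S}
\newcommand{\oW}{\overline W}
\newcommand{\cB}{\mathcal B}
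\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\ep}{\varepsilon}
\newcommand{\ddc}{dd^c}
\newcommand{\Sol}{\mathrm{Sp}_{\mathrm{sol}}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}

\title[Hyperbolic compactifications and representations of $\pi_1$]{Hyperbolic compactifications and negative curvature for varieties with a big semisimple monodromy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a smooth complex quasi-projective variety whose fundamental group has a big and Zariski dense representation in a semisimple algebraic group. Cadorel, Deng and Yamanoi proved that $X$ is of log general type and pseudo Picard hyperbolic.

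Under the same hypothesis we prove that $X$ has a finite \'etale cover whose smooth \emph{projective compactifications} are hyperbolic: outside a proper Zariski closed subset, their subvarieties are of general type, and they are Picard and Kobayashi hyperbolic. Results of this kind were known for variations of Hodge structures and for nilpotent harmonic bundles.

We deduce this from the existence of a negatively curved Finsler metric on $X$. The main new ingredient concerns big representations in simple groups, with unipotent monodromy at infinity: if the Higgs field is not nilpotent, then the logarithmic cotangent bundle is ample outside a proper Zariski closed subset.
\end{abstract}

\maketitle
\tableofcontents

\section{Main results}

\subsection{Hyperbolicity of compactifications and fundamental groups}
Let $X$ be a smooth complex quasi-projective variety of positive dimension. A representation $\varrho$ of $\pi_1(X)$ is \emph{big} if it has infinite image on $\pi_1(V^{\rm norm})$ for every positive-dimensional closed subvariety $V$ through a very general point. Suppose that $\varrho:\pi_1(X)\to G(\bC)$ is big and Zariski dense, with $G$ semisimple. Cadorel, Deng and Yamanoi \cite[Theorem A]{CDY22} (see also \cite{CDY25}) found a proper Zariski closed subset $Z\subset X$ with two properties. Subvarieties not contained in $Z$ are of log general type, and holomorphic maps $\bD^*\to X$ not contained in $Z$ have no essential singularity. For projective $X$ see \cite{Zuo96,Yam10,CCE15,Bru22}, and for coefficients of positive characteristic see \cite{DY24}.

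This theorem says nothing about curves that meet the boundary, and a compactification of $X$ may be rational, as for $X=\bP^1\setminus\{0,1,\infty\}$. In that example, however, a suitable finite \'etale cover compactifies to a curve of genus at least two. Mumford \cite{Mum77} and Nadel \cite{Nad89} found the same phenomenon for locally symmetric varieties. It was extended to bases of variations of Hodge structures by Deng \cite{Den23}, Brunebarbe \cite{Bru20} and Brotbek--Brunebarbe \cite{BB20}. Cadorel--Deng \cite[Theorem B]{CD21} then treated harmonic bundles whose Higgs field is nilpotent and generically injective. Our first result shows that the hypothesis of \cite{CDY22} alone is enough.

\begin{thmx}\label{A}
Let $X$ be a smooth quasi-projective variety, $G$ a semisimple algebraic group over $\bC$, and $\varrho:\pi_1(X)\to G(\bC)$ a big and Zariski dense representation. There is a finite \'etale cover $X'\to X$, defined by a finite index subgroup of $\varrho(\pi_1(X))$, with the following property. Every smooth projective variety $M$ birational to $X'$ contains a proper Zariski closed subset $Z'$ such that:
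\begin{enumerate}[label=\rm(\roman*)]
\item every positive-dimensional subvariety of $M$ not contained in $Z'$ is of general type;
\item every holomorphic map $\bD^*\to M$ whose image is not contained in $Z'$ extends to $\bD$;
\item $M$ is Kobayashi hyperbolic modulo $Z'$.
\end{enumerate}
\end{thmx}

Property (iii) means that the Kobayashi pseudodistance separates each point of $M\setminus Z'$ from every other point. For (i) and (ii) we also locate the exceptional set. Apart from the boundary, it lies over the Zariski closure of the union of the curves with virtually solvable monodromy (Theorem \ref{thm:sol}). Semisimplicity cannot be weakened to reductivity, even when $X$ is of log general type (Example \ref{ex:red}).

Without bigness we obtain the following strengthening of \cite[Corollary B]{CDY22}.

\begin{corx}\label{B}
Let $X$ be a smooth quasi-projective variety with a representation $\pi_1(X)\to\GL_N(\bC)$ whose image is not virtually solvable. Then a finite \'etale cover of $X$ has a dominant rational map to a positive-dimensional smooth \emph{projective} variety with properties {\rm(i)--(iii)} of Theorem \ref{A}.
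\end{corx}

\subsection{A metric of negative curvature}
The earlier results on compactifications rest on the curvature of period domains, or on its analogue for nilpotent Higgs fields. A general representation has no period map, and its harmonic metric only gives nonpositive curvature. We prove that a negatively curved metric exists all the same.

A \emph{log pair} $(\oX,D)$ is a smooth projective variety with a simple normal crossing divisor, and we put $X=\oX\setminus D$. Fix an ample divisor $H$, a K\"ahler form $\omega\in c_1(H)$, a smooth hermitian norm $|\cdot|_{\log}$ on $T_{\oX}(-\log D)$, and a section $s_D$ defining $D$. A \emph{Finsler pseudometric} on a vector bundle is a continuous function $F\ge0$ with $F(\lambda v)=|\lambda|F(v)$. It is a \emph{metric} where it is positive on nonzero vectors. We write $\Delta=\partial^2/\partial z\partial\bar z$.

\begin{dfn}\label{def:neg}
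A Finsler pseudometric $F$ on $T_{\oX}(-\log D)$ is \emph{negatively curved modulo} a proper Zariski closed subset $Z\supset D$ if the following hold for some $\ep>0$. It vanishes over $Z$, it is a metric elsewhere, $F\le |s_D|^{\ep}|\cdot|_{\log}$, and
\begin{equation}\label{eq:neg}
\Delta\log F(f')^2\ \ge\ F(f')^2+\ep\,\omega(f')
\end{equation}
as distributions, for every nonconstant holomorphic map $f:\bD\to X$ with $f(\bD)\not\subset Z$.
\end{dfn}

\begin{thmx}\label{C}
Let $(\oX,D)$ be a log pair such that $X$ satisfies the hypothesis of Theorem \ref{A}. There are a proper Zariski closed subset $Z\subset\oX$ and $\ep>0$ such that:
\begin{enumerate}[label=\rm(\roman*)]
\item $T_{\oX}(-\log D)$ has a Finsler pseudometric which is negatively curved modulo $Z$;
\item if $\iota:(\oW,D_W)\to(\oX,D)$ is a morphism of log pairs, generically finite onto its image, with $\dim W>0$ and $\iota(\oW)\not\subset Z$, then $K_{\oW}+D_W-\ep\,\iota^*H$ is pseudoeffective.
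\end{enumerate}
\end{thmx}

Part (i) also yields a second main theorem with truncation level one (Lemma \ref{lem:cons}). Theorem \ref{C} contains \cite[Theorem A]{CDY22}: a normal variety may be replaced by a resolution, and it is shown in \cite{CDY22} that the hypothesis passes to Galois conjugate varieties. Our proof does not use that theorem. It also uses neither harmonic maps to buildings nor the Nevanlinna theory of semi-abelian varieties.

\subsection{A result in non-abelian Hodge theory}
We call $\Omega_{\oX}(\log D)$ \emph{generically ample} if, for some $m\geq 1$ and some ample line bundle $L$, the sections of $\Sym^m\Omega_{\oX}(\log D)\otimes L^{-1}$ have no common zero on the nonzero tangent vectors of a nonempty Zariski open set. This is stronger than bigness of the tautological line bundle. For example, it fails for a product of two curves. By a \emph{simple group} we mean a connected simple algebraic group with trivial centre, acting on its Lie algebra.

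\begin{thmx}\label{D}
Let $(\oX,D)$ be a log pair and $G$ a simple group. Let $\cB$ be the set of conjugacy classes of big and Zariski dense representations $\pi_1(X)\to G(\bC)$ with unipotent monodromy around $D$. At least one of the following holds.
\begin{enumerate}[label=\rm(\roman*)]
\item $\Omega_{\oX}(\log D)$ is generically ample.
\item $\cB$ is finite, and its members have nilpotent Higgs fields and traces that are algebraic integers.
\end{enumerate}
In particular, a smooth projective variety with a non-rigid, big and Zariski dense representation in a simple group has generically ample cotangent bundle.
\end{thmx}

That a representation with infinite image gives some symmetric differential is proved in \cite{BKT13,BDDM}. The discriminant of the spectral cover is used in \cite{Zuo96,CDY22}, and Finsler metrics built from spectral data appear in \cite{HLM}. Our new point is that the pole divisor of \emph{every} nontrivial spectral projection of the Higgs field is big (Proposition \ref{prop:big}). The integrality in (ii) comes from the counting argument of Esnault--Groechenig \cite{EG18}; see also \cite{KP22,dJE24}. We apply it to $\cB$ in place of the set of cohomologically rigid local systems.

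\subsection{Structure of the paper and remaining questions}
Section \ref{s:pre} collects the tools. Theorem \ref{D} is proved in Sections \ref{s:spec} and \ref{s:nil}. Section \ref{s:fac} reduces semisimple groups to the situation of Theorem \ref{D}. Theorem \ref{C} is proved in Section \ref{s:C}, and Theorem \ref{A} and Corollary \ref{B} in Section \ref{s:A}.

We do not know whether the metric of Theorem \ref{C} can be chosen hermitian, or whether the exceptional set of Theorem \ref{thm:sol} also works for Kobayashi hyperbolicity. Our method does not treat coefficients of positive characteristic.

\subsection*{Convention and notation}
\begin{itemize}
\item Varieties are irreducible. A \emph{morphism of log pairs} is a morphism $\oW\to\oX$ that maps $W$ into $X$.
\item We put $\ddc=\frac{i}{2\pi}\partial\bar\partial$. For a real form $\alpha=\frac{i}{2\pi}\sum\alpha_{jk}dz_j\wedge d\bar z_k$ we write $\alpha(v)=\sum\alpha_{jk}v_j\bar v_k$.
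\item Sections of line bundles on projective varieties are measured with smooth metrics, scaled so that the norms are at most $e^{-2}$. We put $\Lambda=-\log|s_D|^2$.
\item The letters $c,C$ denote positive constants which may change from line to line.
\end{itemize}

\section{Preliminaries and notation}\label{s:pre}

\subsection{Representations of fundamental groups}
We use the following standard facts. For the first two see \cite{Kol95,CDY22}.
\begin{enumerate}[label=(R\arabic*)]
\item\label{R1} A dominant morphism of normal varieties induces a map on $\pi_1$ whose image has finite index. So bigness, and Zariski density in a connected group, are preserved by dominant generically finite pull-back.
\item\label{R2} Let $Y$ be smooth and let $V$ be a connected component of a general fibre of a morphism $Y\to S$. The image of $\pi_1(V)$ in $\pi_1(Y)$ is a normal subgroup which does not depend on $V$.
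\item\label{R3} In a simple group $G$, a subgroup normalized by a Zariski dense subgroup is trivial or Zariski dense. The Zariski dense representations form a Zariski open subset of $\Hom(\pi_1(X),G)$ \cite[Proposition 8.2]{AB94}.
\item\label{R4} A finitely generated subgroup of $\GL_N(\bC)$ is residually finite. It has a finite index subgroup in which no element has a root of unity other than $1$ as an eigenvalue \cite[Theorem 6.11]{Rag72}. Such a subgroup is torsion free.
\end{enumerate}

\subsection{Harmonic bundles}
Let $\omega_P=C\omega-\ddc\sum_i\log(-\log|s_i|^2)$ be a metric of Poincar\'e type on $X$, where the $s_i$ define the components of $D$. The next statement is due to Simpson for curves and to Mochizuki in general. See \cite{Sim90}, \cite{Moc02} and \cite[Chapter 8 and Theorem 25.21]{Moc07}.

\begin{thm}\label{thm:moc}
Let $\tau$ be a semisimple complex representation of $\pi_1(X)$ with unipotent monodromy around $D$. It is the monodromy of the flat connection $\nabla+\theta+\theta^\dagger$ of a tame pure imaginary harmonic bundle $(E,\theta,h)$, where $\nabla$ is the Chern connection. If $\tau$ is irreducible, $h$ is unique up to a scalar. The bundle $E$ extends to a vector bundle $\overline E$ on $\oX$ such that:
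\begin{enumerate}[label=\rm(\alph*)]
\item $\theta$ is a section of $\End(\overline E)\otimes\Omega_{\oX}(\log D)$ with nilpotent residues;
\item $C^{-1}\Lambda^{-C}h_0\le h\le C\Lambda^Ch_0$ for a smooth metric $h_0$ on $\overline E$;
\item the closed semipositive form $g$ defined by $g(v)=\|\theta_v\|^2$ satisfies $g\le C\omega_P$. In particular $g\le C|\cdot|_{\log}^2$.
\end{enumerate}
\end{thm}

We call these harmonic bundles \emph{admissible}. Here $\|\cdot\|$ is the Hilbert--Schmidt norm of $h$. The metric $h$ is real analytic, by elliptic regularity. By uniqueness, $\tr\theta=0$ if $\det\tau$ is trivial. We say that $\theta$ is \emph{nilpotent} if every $\theta_v$ is nilpotent, and \emph{generically injective} if $v\mapsto\theta_v$ is injective at a general point.

Tensor operations preserve harmonic bundles, and the Higgs field of $\End E$ is $[\theta,\cdot]$. Let $s$ be a holomorphic section of a harmonic bundle with $\theta s=0$. The equation $\nabla^2+[\theta,\theta^\dagger]=0$ gives $\ddc\|s\|^2(v)=\|\nabla_vs\|^2+\|\theta_v^\dagger s\|^2$. By the Cauchy--Schwarz inequality,
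\begin{align}
\ddc\log\|s\|^2(v)&\ge \|\theta_v^\dagger s\|^2/\|s\|^2,\label{eq:b1}\\
\ddc\log(1+\|s\|^2)(v)&\ge \big(\|\nabla_vs\|^2+\|\theta_v^\dagger s\|^2\big)/(1+\|s\|^2)^2.\label{eq:b2}
\end{align}
A nonzero nilpotent matrix is not normal. By compactness there is $c_N\in(0,1]$ with $\|[A^\dagger,A]\|^2\ge c_N\|A\|^4$ for all nilpotent $A$ of size $N$. Let $\theta$ be nilpotent, with $E$ of rank $N$, and let $f:\bD\to X$ be holomorphic with $g(f')\not\equiv0$. Applying \eqref{eq:b1} to the section $\theta_{f'}$ of $f^*\End E$ gives the classical estimate
\begin{equation}\label{eq:nil}
\Delta\log g(f')\ge c_N\,g(f').
\end{equation}

\subsection{Potentials of log-log growth}
The next lemma is of a well-known type; compare \cite{Mum77,GZ07}.

\begin{lem}\label{lem:mass}
Let $(\oX,D)$ be a log pair of dimension $n$ and $\Theta$ a smooth closed real $(1,1)$-form on $\oX$. Let $u\in C^\infty(X)$ satisfy $|u|\le C\log\Lambda$ and $\beta:=\Theta+\ddc u\ge0$ on $X$. Then $u$ extends to a $\Theta$-psh function on $\oX$. Moreover $\beta^k$ is integrable for $k\le n$, and
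\[
\int_X\beta^k\wedge\alpha=\int_{\oX}\Theta^k\wedge\alpha
\]
for every smooth closed form $\alpha$ of degree $2n-2k$ on $\oX$.
\end{lem}

\begin{proof}
Scale $\omega$ so that $\omega\ge\Theta$ and $-\Lambda$ is $\omega$-psh. For $0<\delta\le1$ the function $u-\delta\Lambda$ tends to $-\infty$ along $D$, so it is $2\omega$-psh on $\oX$. These functions are bounded in $L^1$, hence uniformly bounded above. So $u$ is bounded above and extends.

Put $u_j=\max(u,-j)$ and $T_j=(\omega+\ddc u_j)^k$. This closed positive current is cohomologous to $\omega^k$. It does not charge $D$, and it equals $(\omega+\ddc u)^k$ on $X\cap\{u>-j\}$. On $\{u\le-j\}$ we have $\Lambda\ge e^{j/C}$. The Chern--Levine--Nirenberg inequality \cite[III.3]{Dem} therefore gives
\[
\int_{\{u\le -j\}}T_j\wedge\omega^{n-k}\le e^{-j/C}\int_{\oX}\Lambda\,T_j\wedge\omega^{n-k}\le C'j^ke^{-j/C}\longrightarrow0 .
\]
Thus $T_j$ converges in mass to the extension by zero of $(\omega+\ddc u)^k|_X$. This extension is then closed and cohomologous to $\omega^k$. Now expand $\beta^k=\big((\omega+\ddc u)-(\omega-\Theta)\big)^k$.
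\end{proof}

We also use Boucksom's criterion \cite{Bou02}. If a closed positive $(1,1)$-current on a compact K\"ahler manifold is smooth and positive definite near some point, then its class is big. The class then contains a K\"ahler current with analytic singularities, smooth on a Zariski open set.

\subsection{Finsler pseudometrics}
Let $F$ be a Finsler pseudometric on $T_U$ and $Q$ a continuous real function on $T_U$. We write $\kappa(F)\ge Q$ if $\Delta\log F(f')^2\ge Q(f')$ as distributions, for every holomorphic $f:\bD\to U$ with $F(f')\not\equiv0$. We use three standard facts about subharmonic functions.
\begin{enumerate}[label=(F\arabic*)]
\item\label{F1} (Ahlfors--Schwarz.) If $\psi:\bD\to[-\infty,\infty)$ is continuous and $\Delta\psi\ge e^\psi$, then $e^{\psi(0)}\le2$.
\item\label{F2} Let $F=\max_iF_i$ for a finite family with $\kappa(F_i)\ge Q_i$. If $Q_i\ge Q$ on $\{F_i=F\}$ for all $i$, then $\kappa(F)\ge Q$.
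\item\label{F3} An inequality $\Delta\psi\ge q$, with $q$ locally bounded, extends across a discrete set near which $\psi$ is bounded above.
\end{enumerate}
In coordinates adapted to $D=\{z_1\cdots z_l=0\}$, consider the discs
\[
\zeta\mapsto(z_1e^{a_1\zeta},\dots,z_le^{a_l\zeta},z_{l+1}+a_{l+1}\zeta,\dots,z_n+a_n\zeta).
\]
They show that there is $c>0$ such that
\begin{equation}\label{eq:disc}
\text{every $v\in T_X$ with $|v|_{\log}\le c$ equals $f'(0)$ for some holomorphic $f:\bD\to X$.}
\end{equation}

\begin{lem}\label{lem:norm}
Let $U\subset X$ be a nonempty Zariski open set and $F$ a Finsler metric on $T_U$ with $\kappa(F)\ge\ep\omega$, where $0<\ep\leq1$. Assume one of the following:
\begin{enumerate}[label=\rm(\alph*)]
\item $F\le C|\cdot|_{\log}$;
\item $F(f'(0))\le C$ for all holomorphic $f:\bD\to X$ with $f(0)\in U$.
\end{enumerate}
Then there is a nonzero section $t$ of a line bundle on $\oX$, vanishing on $\oX\setminus U$, and a pseudometric $\widetilde F$ which is negatively curved modulo $\{t=0\}$ and satisfies $\widetilde F\ge|t|F$ on $U$.
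\end{lem}

\begin{proof}
By \eqref{eq:disc}, (b) implies (a). Choose $t\ne0$ in $H^0(\oX,kH)$ vanishing on $\oX\setminus U$. Then $|t|\le C|s_D|$. For $\delta=\ep/2k$ we have $\kappa(|t|^\delta F)\ge\ep\omega/2$ on $\{t\neq0\}$. If $\Theta_i$ is the curvature form of the metric used for $s_i$, then on $X$
\[
\ddc|s_i|^{2\delta}(v)=|s_i|^{2\delta}\Big(\delta^2\big|\partial\log|s_i|^2(v)\big|^2-\delta\Theta_i(v)\Big).
\]
So $w=\delta'\sum_i|s_i|^{2\delta}$ satisfies $\ddc w+\ep\omega/4\ge c|s_D|^{2\delta}|\cdot|_{\log}^2$ when $\delta'>0$ is small. For small $c'>0$ put $\widetilde F=c'|t|^\delta e^{w/2}F$. Then $\widetilde F\le|s_D|^\delta|\cdot|_{\log}$, and $\kappa(\widetilde F)\ge\widetilde F^2+\ep\omega/4$ on $\{t\ne0\}$. The extension of $\widetilde F$ by zero is continuous, and \ref{F3} gives \eqref{eq:neg}. Finally rescale $t$.
\end{proof}

Part (i) of the next lemma is a variant of the criterion in \cite[Theorem A]{DLSZ}.

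\begin{lem}\label{lem:cons}
\begin{enumerate}[label=\rm(\roman*)]
\item Let $f:\bD^*\to\oX$ be holomorphic. If a continuous function $\psi:\bD^*\to[-\infty,\infty)$ satisfies $\Delta\psi\ge e^\psi+\ep\omega(f')$, then $f$ extends to $\bD$.
\item If $F$ is negatively curved modulo $Z$, then $X$ is Picard and Kobayashi hyperbolic modulo $Z$. Moreover, every entire curve $f:\bC\to\oX$ not contained in $Z$ satisfies
\[
\ep\,T_f(r,H)\le N^{(1)}_f(r,D)+O(\log r)
\]
for $r$ outside a set of finite measure.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Apply \ref{F1} on the disc with centre $z$ and radius $|z|<1/2$. It shows that $\psi+\log|z|^2$ is bounded above near $0$. This function is then subharmonic on $\bD$, so $f^*\omega$ has finite mass near $0$. By Bishop's theorem \cite{Bis64} the closure of the graph of $f$ is analytic, so $f$ extends.

(ii) Picard hyperbolicity follows from (i). By \ref{F1}, the length pseudodistance of $F$ is at most a constant times the Kobayashi pseudodistance. This gives Kobayashi hyperbolicity modulo $Z$.

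For a nonconstant entire curve put $\psi=\log F(f')^2$ and $\gamma=\frac i{2\pi}e^\psi dz\wedge d\bar z$. Since $F\le|\cdot|_{\log}$, we have $\ddc\psi+[f^{-1}(D)]\ge\ep f^*\omega+\gamma$, where $f^{-1}(D)$ is reduced. Let $T_\gamma$ be the characteristic function of $\gamma$. Jensen's formula and the concavity of the logarithm give
\[
\ep T_f(r,H)+T_\gamma(r)\le N_f^{(1)}(r,D)+\frac12\log\int_0^{2\pi}e^{\psi(re^{it})}dt+O(1).
\]
By Borel's growth lemma the logarithm is at most $O(\log^+T_\gamma(r)+\log r)$ outside a set of finite measure.
\end{proof}

\section{Positivity from the spectral cover}\label{s:spec}

\begin{thm}\label{thm:ample}
Let $(\oX,D)$ be a log pair of dimension $n$ and $G$ a simple group. Let $\tau:\pi_1(X)\to G(\bC)$ be big and Zariski dense, with unipotent monodromy around $D$. If its Higgs field $\theta$ is not nilpotent, then $\theta$ is generically injective and $\Omega_{\oX}(\log D)$ is generically ample.
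\end{thm}

We keep these hypotheses throughout the section.

\subsection{Spectral forms and spectral projections}
The endomorphisms $\theta_v$ commute, so they can be triangularized simultaneously over a finite extension of $\bC(X)$. Hence there are a log pair $(\oY,D_Y)$ and a generically finite surjection $\pi:\oY\to\oX$, with $D_Y=\pi^{-1}(D)$, such that
\[
\det(T-\pi^*\theta)=\prod_{i=1}^s(T-\eta_i)^{m_i}
\]
for distinct rational sections $\eta_i$ of $\pi^*\Omega_{\oX}(\log D)$. These sections are regular, because their coefficients are integral over the local rings of $\oY$.

The residue of $\pi^*\theta$ along a component of $D_Y$ is a sum of commuting nilpotent endomorphisms. So each $\eta_i$, viewed as a logarithmic form on $\oY$, has zero residues. It is therefore a holomorphic one-form on $\oY$, and in particular it is closed. Since $\sum m_i\eta_i=0$ and $\theta$ is not nilpotent, we have $s\ge2$.

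For $i\ne j$ let $Z_{ij}\subsetneq\oY$ be the zero locus of $\eta_i-\eta_j$ as a section of $\pi^*\Omega_{\oX}(\log D)$. On $Z_{ij}$ it also vanishes as a section of $\Omega_{\oY}(\log D_Y)$. Therefore
\begin{equation}\label{eq:leaf}
\text{$\eta_i-\eta_j$ pulls back to zero on every prime divisor contained in $Z_{ij}$,}
\end{equation}
whether or not that divisor lies in $D_Y$.

We use the same letters for the pull-backs of $\tau,\overline E,\theta,h$. Let $Y^\circ\subset Y$ be the set where $\pi$ is \'etale, with the $Z_{ij}$ removed. On $Y^\circ$ we have the decomposition $E=\bigoplus E_i$ into joint generalized eigenspaces. For $I\subset\{1,\dots,s\}$ put $E_I=\bigoplus_{i\in I}E_i$, and let $p_I$ be the projection onto $E_I$ along $E_{I^c}$. It is holomorphic and commutes with $\theta$.

For disjoint nonempty sets $I,I'$ put
\[
\sigma_{I,I'}=\prod_{i\in I,\,j\in I'}(\eta_i-\eta_j)^{m_im_j}.
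\]
Let $w$ be a local section of $\pi^*T_{\oX}(-\log D)$, and put $\chi_I(T)=\prod_{i\in I}(T-\eta_i(w))^{m_i}$. Up to sign, $\sigma_{I,I'}(w)$ is the resultant of $\chi_I$ and $\chi_{I'}$. So $\sigma_{I,I'}(w)=A\chi_I+B\chi_{I'}$, where $A$ and $B$ are universal polynomials in $T$ and the $\eta_i(w)$. As $\chi_I(\theta_w)$ kills $E_I$ and $\chi_{I'}(\theta_w)$ kills $E_{I'}$, we get
\begin{equation}\label{eq:res}
\sigma_{I,I'}(w)\,p_I=(B\chi_{I'})(\theta_w)\quad\text{on }E_{I\cup I'}.
\end{equation}

From now on $I$ is nonempty and proper, and $\sigma_I=\sigma_{I,I^c}$. By \eqref{eq:res}, $p_I$ is a meromorphic section of $\End\overline E$ on $\oY$. After blowing up $\oY$, we may assume that each $p_I$ is a meromorphic section of a line subbundle. It has no zero divisor, since its trace is a positive constant. So there is an effective divisor $R_I$ such that $s_{R_I}p_I$ is holomorphic and nowhere zero. By \eqref{eq:res}, $\sigma_I(w)p_I$ is holomorphic for all $w$. Hence
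\begin{equation}\label{eq:van}
\sigma_I\in H^0\big(\oY,\ \pi^*\Sym^{\deg\sigma_I}\Omega_{\oX}(\log D)\otimes\cO(-R_I)\big).
\end{equation}

\subsection{Bigness of the pole divisors}

\begin{prop}\label{prop:big}
For every nonempty proper subset $I$, the divisor $R_I$ is big.
\end{prop}

\begin{proof}
Write $p=p_I$ and $R=R_I$. In this proof $\omega$ is a K\"ahler form on $\oY$.

\smallskip
\noindent\emph{Step 1. A semipositive form in the class of $R$.}
Let $\Theta$ be the curvature form of the chosen metric on $\cO(R)$, and put $u=\log(|s_R|^2+\|s_Rp\|^2)$. This function is smooth on $Y$, and $|u|\le C\log\Lambda$ by Theorem \ref{thm:moc}(b). On $Y\setminus R$ the form $\beta=\Theta+\ddc u$ equals $\ddc\log(1+\|p\|^2)$. It is real analytic there, and \eqref{eq:b2} gives
\begin{equation}\label{eq:beta}
\beta(v)\ge\frac{\|\nabla_vp\|^2+\|[\theta_v^\dagger,p]\|^2}{(1+\|p\|^2)^2}.
\end{equation}
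So Lemma \ref{lem:mass} applies. Let $\nu$ be the maximal rank of $\beta$. If $\nu=n$, then $R$ is big by Boucksom's criterion. We assume that $\nu<n$ and derive a contradiction.

\smallskip
\noindent\emph{Step 2. A partial Albanese map.}
Put
\[
\cN=\{\xi\in H^0(\oY,\Omega_{\oY}^1)\ :\ \xi\wedge\beta^\nu=0\text{ on }Y\}.
\]
At a point where $\beta$ has rank $\nu$, the equation $\xi\wedge\beta^\nu=0$ says that $\xi$ vanishes on $\ker\beta$.

\begin{claim}
$\cN$ is the $(1,0)$-part of the kernel of cup product with $c_1(R)^\nu$ on $H^1(\oY,\bC)$.
\end{claim}

Indeed, if $\xi\in\cN$, then Lemma \ref{lem:mass} gives $\int\xi\wedge\Theta^\nu\wedge\alpha=0$ for every closed form $\alpha$. Conversely, if $\xi\wedge\Theta^\nu$ is exact, the same lemma gives $\int_Yi\xi\wedge\bar\xi\wedge\beta^\nu\wedge\omega^{n-\nu-1}=0$. The integrand is nonnegative, so it vanishes, and $\xi\in\cN$. This proves the claim.

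Since $c_1(R)$ is rational, this kernel is a rational Hodge substructure. It defines a quotient $A$ of the Albanese variety of $\oY$ and a morphism $a:\oY\to A$ with $a^*H^0(A,\Omega_A^1)=\cN$. On a dense open set, $da$ vanishes on $\ker\beta\ne0$. So the general fibre of $a$ has positive dimension.

\smallskip
\noindent\emph{Step 3. A general fibre of $a$ does not meet $R$.}
Write $i\sim j$ if $\eta_i-\eta_j\in\cN$. This is an equivalence relation, and $J$ will run through its classes.

\begin{claim}\label{cl:split}
On $Y^\circ$ we have $\|p\|^2=\sum_J\|p|_{E_J}\|^2$.
\end{claim}

By real analyticity there is a dense open set of points $y\in Y^\circ$ where $\beta$ has rank $\nu$ and $(\eta_i-\eta_j)\wedge\beta^\nu\ne0$ for all $i\not\sim j$. At such a point take a general $v\in\ker\beta_y$. Then $\eta_i(v)=\eta_j(v)$ if and only if $i\sim j$. So the generalized eigenspaces of $\theta_v$ are the $E_J$.

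By \eqref{eq:beta} we have $[\theta_v^\dagger,p]=0$, that is, $[\theta_v,p^\dagger]=0$. Thus both $p$ and $p^\dagger$ preserve each $E_J$, and $p^\dagger|_{E_J}$ is the adjoint of $p|_{E_J}$. The $E_J$ need not be orthogonal, but the trace is additive over invariant summands:
\[
\|p\|^2=\tr(p^\dagger p)=\sum_J\tr(p^\dagger p|_{E_J})=\sum_J\|p|_{E_J}\|^2 .
\]
The claim follows by continuity.

Now let $y\in\oY$ lie on no $Z_{ij}$ with $i\sim j$, $i\neq j$. Choose a section $w$ of $\pi^*T_{\oX}(-\log D)$ near $y$ such that $\eta_i(w)\ne\eta_j(w)$ at $y$ for all these pairs. By Theorem \ref{thm:moc}(c), $\|\theta_w\|$ is bounded near $y$. If $I\cap J$ or $J\setminus I$ is empty, then $p|_{E_J}$ is zero or the identity. Otherwise \eqref{eq:res}, applied to the pair $(I\cap J,J\setminus I)$, shows that $\|p|_{E_J}\|$ is bounded near $y$. By Claim \ref{cl:split}, $\|p\|$ is bounded near $y$. Since $\|p\|\ge c\,|s_R|^{-1}\Lambda^{-C}$, we conclude that $y\notin R$.

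Hence each component $P$ of $R$ lies in some $Z_{ij}$ with $i\sim j$. By \eqref{eq:leaf}, there is a one-form on $A$ whose pull-back to $P$ is zero and whose pull-back to $\oY$ is not. So $a(P)\ne a(\oY)$, as required.

\smallskip
\noindent\emph{Step 4. Conclusion.}
Let $V$ be a connected component of a very general fibre of $a$. It is smooth, projective, positive-dimensional and disjoint from $R$. By Lemma \ref{lem:mass} with $\Theta=0$, the function $\log(1+\|p\|^2)$ extends from $V\cap Y$ to a psh function on $V$. So it is constant. By \eqref{eq:beta}, $\nabla_vp=0$ and $[\theta_v^\dagger,p]=0$ for all $v$ tangent to $V\cap Y$. As $\bar\partial p=0$ and $[\theta,p]=0$, the section $p$ is flat on $V\cap Y$.

So $\tau(\pi_1(V\cap Y))$ commutes with an idempotent different from $0$ and $1$. The group $G$ acts irreducibly, so this subgroup is not Zariski dense. It is then trivial by \ref{R2} and \ref{R3}. This contradicts the bigness of $\tau$ on $Y$.
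\end{proof}

\subsection{Proof of Theorem \ref{thm:ample}}
\emph{Step 1. The $\eta_i$ generically span the cotangent space.}
Let $r$ be the generic rank of $(\eta_1,\dots,\eta_s)$, and suppose that $r<n$. Fix $I$ and let $P$ be a component of $R_I$. By \eqref{eq:van}, $P$ lies in some $Z_{ij}$. Near a smooth point of $P$ write $\eta_k=d\phi_k$ and $\phi=(\phi_1,\dots,\phi_s)$.

Suppose that $\phi|_P$ has rank $r$ at this point. Then $\phi$ has constant rank $r$ nearby, and $\phi$ and $\phi|_P$ have the same image germ. By \eqref{eq:leaf}, $\phi_i-\phi_j$ is constant on $P$. So it is constant, which is absurd. Hence the $\eta_k$ have rank less than $r$ on $P$.

It follows that the closed positive form $\Xi=(i\sum\eta_k\wedge\bar\eta_k)^r\wedge\omega^{n-r-1}$ satisfies $\int_{R_I}\Xi=0$. But $\Xi\neq0$, and the big class $c_1(R_I)$ is the sum of a K\"ahler class and an effective class. This is a contradiction. So $r=n$, and in particular $\theta$ is generically injective.

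\smallskip
\noindent\emph{Step 2. Symmetric differentials.}
Let $v\ne0$ be a tangent vector at a point of $Y^\circ$ where the $\eta_i$ span. The numbers $\eta_i(v)$ are not all zero, and $\sum m_i\eta_i(v)=0$. So they are not all equal, and $\sigma_I(v)\ne0$ for $I=\{i:\eta_i(v)=\eta_1(v)\}$.

Take $m$ large and divisible, and put $k_I=m/\deg\sigma_I$. By Proposition \ref{prop:big}, the divisor $k_IR_I-\pi^*H$ has a nonzero section $t_I$. By \eqref{eq:van},
\[
\widetilde\sigma_I=t_I\,(\sigma_I/s_{R_I})^{k_I}\in H^0\big(\oY,\pi^*(\Sym^m\Omega_{\oX}(\log D)\otimes\cO(-H))\big).
\]
These sections have no common zero on the nonzero tangent vectors of a Zariski open set.

For $1\le l\le\deg\pi$, take the $l$-th elementary symmetric function of the values of $\widetilde\sigma_I$ on a general fibre of $\pi$. It is locally bounded on $\oX$, so it extends to a section of $\Sym^{lm}\Omega_{\oX}(\log D)\otimes\cO(-lH)$. Over a Zariski open set, a common zero of these sections is a zero of all branches of all the $\widetilde\sigma_I$. Raising them to the powers $(\deg\pi)!/l$ shows that $\Omega_{\oX}(\log D)$ is generically ample. \qed

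\section{Nilpotent Higgs fields and integrality}\label{s:nil}

\subsection{Proof of Theorem \ref{D}}
By Theorem \ref{thm:ample}, it is enough to prove the following.

\begin{prop}\label{prop:int}
In the notation of Theorem \ref{D}, assume that every member of $\cB$ has nilpotent Higgs field. Then $\cB$ is finite. Its members are rigid among the representations in $G$ with unipotent monodromy around $D$, and their traces are algebraic integers.
\end{prop}

We need Drinfeld's form of the theorem on companions. We use the split form of $G$ over $\bQ$, and fix embeddings of $\Qb$ in the fields $\Qb_\ell$.

\begin{thm}[{\cite[Theorem 1.4.1]{Dri18}}]\label{thm:dri}
Let $X_k$ be a smooth connected variety over a finite field $k$, and let $\ell_0,\ell$ be primes invertible in $k$. There is a bijection $\tau\mapsto\tau'$ from the conjugacy classes of continuous Zariski dense representations $\pi_1^{\text{\rm\'et}}(X_k)\to G(\Qb_{\ell_0})$ to those with values in $G(\Qb_\ell)$. At each closed point, the characteristic polynomials of Frobenius for $\tau$ and $\tau'$ have algebraic coefficients and are equal.
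\end{thm}

\begin{proof}[Proof of Proposition \ref{prop:int}]
We may assume that $\cB\ne\emptyset$. Steps 3 and 4 follow \cite{EG18}.

\smallskip
\noindent\emph{Step 1. Finiteness and rigidity.}
By \eqref{eq:nil}, \ref{F1} and \eqref{eq:disc}, we have $\|\theta_v\|\le C|v|_{\log}$ with one constant $C$ for all $\tau\in\cB$. A flat section $e$ along a path with velocity $v+\bar v$ satisfies $|\frac d{dt}\log\|e\||\le2\|\theta_v\|$. So for fixed $\gamma\in\pi_1(X)$ the set $\{\tr\tau(\gamma):\tau\in\cB\}$ is bounded. It is stable under $\Aut(\bC)$, because $\cB$ is. Hence it consists of algebraic numbers.

Let $\cR\subset\Hom(\pi_1(X),G)$ be the closed subset, defined over $\bQ$, where the monodromy around $D$ is unipotent. Consider the finitely many irreducible components $P$ of $\cR$ that contain a Zariski dense representation. They are defined over $\Qb$. By \ref{R3} we can choose a Zariski dense $\tau_P\in P(\bC)$ which lies on no proper $\Qb$-subvariety of $P$. The kernel of $\tau_P$ is contained in the kernel of every member of $P$. So members of $\cB$ lie only on components for which $\tau_P$ is big.

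If $\tau_P$ is big, its traces are algebraic, so all trace functions are constant on $P$. Two Zariski dense representations with the same character differ by an automorphism of $G$. So the Zariski dense points of $P$ form finitely many conjugacy classes, each of dimension $\dim G$. As $P$ is irreducible, they form a single class. This proves finiteness and rigidity. It also shows that each member of $\cB$ has a representative over $\Qb$.

\smallskip
\noindent\emph{Step 2. Bigness is tested on finitely many curves.}
Suppose that $\tau_P$ is not big. Then it has finite monodromy on some curve which avoids being contained in any prescribed countable union of proper subvarieties. Take a finite \'etale cover of a smooth affine part of such a curve. We get a smooth affine curve $C_P\to X$ on which $\tau_P$ is trivial and every member of $\cB$ has infinite monodromy. Every member of $P$ is trivial on $C_P$. Therefore a Zariski dense point of $\cR$ belongs to $\cB$ if and only if it is nontrivial on every $C_P$.

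\smallskip
\noindent\emph{Step 3. Reduction modulo $p$.}
Represent the members of $\cB$ in $\GL_N(\cO_K[1/b])$, where $N=\dim G$, $K$ is a number field and $b\geq1$. Fix a prime $\ell_0\nmid b$. Then the members of $\cB$ extend to continuous $\ell_0$-adic representations of $\pi_1^{\text{\rm\'et}}(X)$. Only finitely many primes divide the pro-orders of their images.

Spread out $(\oX,D)$, the maps $C_P\to X$ and the smooth compactifications of the $C_P$ over a finitely generated ring. Take a closed point of good reduction, with residue field $k$ of characteristic $p$. We choose $p$ different from those primes and prime to $\ell_0b$. Let $\Pi$ be the tame fundamental group of $X_{\bar k}$.

The specialization map $\pi_1^{\text{\rm\'et}}(X)\to\Pi$ is surjective, and it is bijective on maximal prime-to-$p$ quotients. It sends loops around $D$ to topological generators of the inertia groups, and it is compatible with the specialization maps of the $C_P$. See \cite[Expos\'e XIII]{SGA1} and \cite{EG18}.

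For $\ell\ne p$, let $\cB_\ell$ be the set of conjugacy classes of continuous Zariski dense representations $\Pi\to G(\Qb_\ell)$ that are unipotent on inertia and nontrivial on every $C_{P,\bar k}$. By Step 2, any isomorphism $\Qb_\ell\simeq\bC$ gives an injection $\cB_\ell\to\cB$. By the choice of $p$, we have $|\cB_{\ell_0}|=|\cB|$.

\smallskip
\noindent\emph{Step 4. Companions.}
Frobenius permutes the finite set $\cB_{\ell_0}$. Enlarge $k$ so that it acts trivially and $X_k$ has a rational point. Let $\tau\in\cB_{\ell_0}$. Its Frobenius twist is its conjugate by an element $\gamma\in G(\Qb_{\ell_0})$. This element normalizes the compact group $\tau(\Pi)$, which spans the matrix algebra. So it normalizes an order in that algebra, and as $\det\gamma=1$ it lies in a compact subgroup. Therefore $\tau$ extends continuously to $\pi_1^{\text{\rm\'et}}(X_k)$.

Let $\tau'$ be the companion of this extension given by Theorem \ref{thm:dri}. We check that its restriction to the geometric fundamental group lies in $\cB_\ell$.
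\begin{itemize}
\item The geometric fundamental group is normal with abelian quotient. So its image is Zariski dense, by \ref{R3}.
\item On any smooth curve mapping to $X_k$, the inertia groups at infinity act unipotently through $\tau$. Compatible representations on a curve have compatible semisimplified local monodromies \cite[Th\'eor\`eme 9.8]{Del73}. So inertia also acts unipotently through $\tau'$, and in particular tamely. Tameness on all curves implies tameness along $D$ \cite[Theorem 1.1]{KS10}. Curves transverse to $D$ then show that $\tau'$ is unipotent on the inertia groups of $\Pi$.
\item The sheaves $\tau$ and $\tau'$ are irreducible with trivial determinant, hence pure of weight zero \cite[VII.7]{Laf02}. So their pull-backs to $C_{P,k}$ are geometrically semisimple \cite[3.4.1]{Del80}. They have the same $L$-function. By \cite[3.3.1]{Del80}, the number of its poles of modulus $1/|k|$, counted with multiplicity, is $\dim H_c^2$. This is the dimension of the space of geometric coinvariants. Hence $\tau'$ is nontrivial on $C_{P,\bar k}$, because $\tau$ is.
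\end{itemize}
A Zariski dense subgroup of $G$ has trivial centralizer. So $\tau'$ is determined by its geometric restriction, and $\tau\mapsto\tau'$ is an injection $\cB_{\ell_0}\to\cB_\ell$. By counting, $\cB_\ell\to\cB$ is bijective for every $\ell\ne p$ and every isomorphism $\Qb_\ell\simeq\bC$. Thus the traces of the members of $\cB$ are integral at all places dividing $b$. They are integral at the other finite places by the choice of $b$.
\end{proof}

\subsection{Elementary pairs}
For period maps the next lemma is classical.

\begin{lem}\label{lem:disc}
Let $(E,\theta,h)$ be an admissible harmonic bundle on $X$ with $\theta$ nilpotent. If its monodromy $\tau$ is big and has discrete image $\Gamma\subset\GL_N(\bC)$, then $\theta$ is generically injective.
\end{lem}

\begin{proof}
After a finite \'etale cover, $\Gamma$ is torsion free. The metric $h$ defines a smooth map $\Phi$ from $X$ to the Riemannian manifold $\Gamma\backslash\GL_N(\bC)/U(N)$, which induces $\tau$ on $\pi_1$. Up to a constant factor,
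\[
|d\Phi(v+\bar v)|^2=\|\theta_v+\theta_v^\dagger\|^2=2g(v),
\]
because $\tr\theta_v^2=0$.

Let $X^\circ$ be the Zariski open set where $\theta$ has maximal rank $\nu$, and suppose that $\nu<n=\dim X$. On $X^\circ$ the map $\Phi$ has constant rank $2\nu$. Its fibres are closed complex submanifolds of $X^\circ$ of dimension $n-\nu$. Integrate their $\omega$-volumes against the $2\nu$-dimensional Hausdorff measure on $\Phi(X^\circ)$. By the coarea formula, the result is a constant times $\int_{X^\circ}g^\nu\wedge\omega^{n-\nu}$, which is finite by Theorem \ref{thm:moc}(c).

So the fibre through almost every point has finite volume. Its closure in $\oX$ is algebraic, by the theorems of Bishop and Chow. Thus a very general point lies on a positive-dimensional subvariety contracted by $\Phi$. This contradicts the bigness of $\tau$.
\end{proof}

\begin{dfn}
A log pair $(\oS,B)$, or its interior $S$, is \emph{elementary} if $S$ carries an admissible harmonic bundle with generically injective Higgs field $\theta$, and one of the following holds:
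\begin{enumerate}[label=(\Roman*)]
\item $\Omega_{\oS}(\log B)$ is generically ample;
\item $\theta$ is nilpotent.
\end{enumerate}
\end{dfn}

\begin{cor}\label{cor:elem}
If the set $\cB$ of Theorem \ref{D} is nonempty, then $(\oX,D)$ is elementary.
\end{cor}

\begin{proof}
If some member of $\cB$ has non-nilpotent Higgs field, we apply Theorem \ref{thm:ample}. Otherwise Proposition \ref{prop:int} applies. The representation $\widetilde\tau=\bigoplus_{\tau\in\cB}\tau$ is then big, with nilpotent Higgs field.

For each $\gamma$, the polynomial $\prod_{\tau\in\cB}(T-\tr\tau(\gamma))$ lies in $\bZ[T]$. Choose $\delta_1,\dots,\delta_r\in\pi_1(X)$ whose images under each $\tau$ span the matrix algebra. If $\widetilde\tau(\gamma)$ stays in a bounded set, the numbers $\tr\tau(\gamma\delta_j)$ take finitely many values. These numbers determine $\widetilde\tau(\gamma)$. So $\widetilde\tau$ has discrete image, and Lemma \ref{lem:disc} applies.
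\end{proof}

\section{A factorisation result}\label{s:fac}

A \emph{modified cover} of $X$ is a composite $X_1\to\widehat X\to X$. Here $\widehat X\to X$ is a connected finite \'etale cover, and $X_1\to\widehat X$ is a proper birational morphism from a smooth quasi-projective variety. Since $\pi_1(X_1)=\pi_1(\widehat X)$, a composite of modified covers is a modified cover. We use two known results.

\begin{prop}[{\cite{Kol95} in the projective case, \cite{CDY22} in general}]\label{prop:sha}
Let $\tau$ be a complex linear representation of $\pi_1(X)$. There are a modified cover $X_1\to X$, a dominant morphism $q:X_1\to S$ with connected general fibres to a smooth quasi-projective variety, and a big representation $\tau_S$ of $\pi_1(S)$ such that $q^*\tau_S$ is the pull-back of $\tau$.
\end{prop}

\begin{thm}[{Esnault--Kerz \cite[Theorem 1.3]{EK23}}]\label{thm:EK}
For a complex linear algebraic group $G$, the representations with quasi-unipotent monodromy at infinity are Zariski dense in $\Hom(\pi_1(X),G)$.
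\end{thm}

\begin{prop}\label{prop:fac}
Let $X$ be as in Theorem \ref{A}. There are a modified cover $\mu:X_1\to X$ and dominant morphisms $q_j:X_1\to S_j$, $1\le j\le k$, to elementary varieties, such that $q=(q_1,\dots,q_k)$ is generically finite onto its image.
\end{prop}

\begin{proof}
Among all modified covers with $k\ge0$ dominant morphisms to elementary varieties, choose one for which $\dim q(X_1)$ is maximal. After a further \'etale cover, the Zariski closure of $\varrho(\pi_1(X_1))$ is the identity component $G^\circ$. Suppose that a component $V$ of a general fibre of $q$ has positive dimension. Let $N$ be the image of $\pi_1(V)$ in $\pi_1(X_1)$.

As $\varrho(N)$ is infinite, it has nontrivial image in some simple quotient $G_1$ of $G^\circ$. So the Zariski dense representations $\pi_1(X_1)\to G_1(\bC)$ that are nontrivial on $N$ form a nonempty Zariski open set. By Theorem \ref{thm:EK} this set contains a representation $\tau$ with quasi-unipotent monodromy at infinity. By \ref{R2} and \ref{R3}, $\tau(N)$ is Zariski dense.

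Pass to a finite \'etale cover on which the image of $\tau$ is as in \ref{R4}, and apply Proposition \ref{prop:sha}. We get a modified cover $X_2\to X_1$, a morphism $q_{k+1}:X_2\to S$, and a big Zariski dense representation $\tau_S$ in $G_1$. Its image is $\tau(\pi_1(X_2))$, because $q_{k+1}$ has connected general fibres.

Extend $q_{k+1}$ to a morphism of log pairs. Each boundary component of $\oS$ is dominated by a boundary component of $\oX_2$. So a positive power of the monodromy of $\tau_S$ around it is a local monodromy of $\tau$ on $\oX_2$. The latter is a product of commuting quasi-unipotent elements. Thus $\tau_S$ is quasi-unipotent at infinity, and hence unipotent at infinity by the choice of the cover. By Corollary \ref{cor:elem}, $S$ is elementary.

The representation $\tau$ has infinite monodromy on the components of a general fibre of $X_2\to q(X_1)$. So $q_{k+1}$ does not contract them. This contradicts maximality.
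\end{proof}

\section{Proof of Theorem \ref{C}}\label{s:C}

Take $\mu$ and $q_j$ as in Proposition \ref{prop:fac}. Extend them to morphisms of log pairs $\oX_1\to\oX$ and $\oX_1\to\oS_j$. Let $(E_j,\theta_j,h_j)$ be the harmonic bundle on $S_j$, with associated form $g_j$. We omit pull-back symbols.

\subsection{Metrics on elementary pairs}

\begin{lem}\label{lem:elem}
An elementary pair $(\oS,B)$ has a pseudometric $F$ which is negatively curved modulo a proper Zariski closed subset, and which satisfies $F^2\ge|t|^2\omega$ for a nonzero section $t$ of a line bundle on $\oS$.
\end{lem}

\begin{proof}
By Lemma \ref{lem:norm}, it suffices to find a metric $F$ on a Zariski open set with $\kappa(F)\ge\ep\omega$ and $|t|^2\omega\le F^2\le C|\cdot|_{\log}^2$. Below, $t$ may change from line to line.

\smallskip
\noindent\emph{Case} (I). Let $\sigma_1,\dots,\sigma_r$ be a basis of the sections of $\Sym^m\Omega_{\oS}(\log B)\otimes L^{-1}$, with $m,L$ as in the definition. Give $L$ a metric of positive curvature $\Theta_L$, and put $F(v)^{2m}=\sum|\sigma_i(v)|^2$. Then $\kappa(F)\ge\Theta_L/m$. The upper bound is clear. The lower bound follows from the Nullstellensatz on the projectivized logarithmic tangent bundle.

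\smallskip
\noindent\emph{Case} (II). We argue as in \cite{CD21}. The closed semipositive forms $g$ and $C\omega_P-g$ have finite mass. By the Skoda--El Mir theorem their extensions by zero are closed positive currents. Write the first as $\Theta+\ddc u$ with $\Theta$ smooth. The potentials of both currents are bounded above, so $-C\log\Lambda\le u\le C$.

By Boucksom's criterion there is a K\"ahler current $\Theta+\ddc\psi$ with analytic singularities. For small $\delta>0$ put $\varphi=\psi-u-\delta\Lambda$. On a Zariski open set $\varphi$ is smooth, and
\begin{equation}\label{eq:phi}
g+\ddc\varphi\ge\ep\omega,\qquad |t|^2\le e^{\varphi}\le C .
\end{equation}
Put $F^2=e^{c_N\varphi}g$. By \eqref{eq:nil}, $\kappa(F)\ge c_N(g+\ddc\varphi)\ge c_N\ep\omega$. The upper bound follows from Theorem \ref{thm:moc}(c). The map $\theta:T_{\oS}(-\log B)\to\End\overline E$ is algebraic and generically injective. So $g\ge|t|^2\omega$ by Theorem \ref{thm:moc}(b), and this gives the lower bound.
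\end{proof}

\subsection{Proof of (i)}
Lemma \ref{lem:elem} gives on each $\oS_j$ a pseudometric $F_j$, a section $t_j$, an ample $\bQ$-divisor $H_j$ and a K\"ahler form $\omega_j\in c_1(H_j)$ such that
\[
\kappa(F_j)\ge F_j^2+\omega_j\ \text{ on } S_j,\qquad F_j^2\ge|t_j|^2\omega_j .
\]
The divisor $\sum H_j$ is big on $\oX_1$. So for some $l\geq1$ there is a nonzero section $t_0$ of $l\sum H_j-H$. We measure it with a metric of curvature $l\sum\omega_j-\omega$.

Choose a nonempty Zariski open set $U\subset X$ over which $\mu$ is finite \'etale, so small that the following hold on $U_1=\mu^{-1}(U)$.
\begin{itemize}
\item The map $q$ is an immersion, and none of $t_0,\dots,t_k$ vanishes.
\item The Higgs field $\theta_j$ is injective at the points of $q_j(U_1)$.
\item At these points the $\sigma_i$ have no common zero in case (I), and $\varphi$ is smooth and satisfies \eqref{eq:phi} in case (II).
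\end{itemize}

The function $F_*=\max_jF_j$ is a metric on $T_{U_1}$, and $\kappa(F_*)\ge F_*^2$ by \ref{F2}. We modify it so that its curvature dominates all the $\omega_j$ at once. Choose $C$ with $\ddc\log|t_j|^2\ge-C\omega_j$ for all $j$, and put $\delta=1/(C+1)$. Define a metric $\widetilde F_j$ on $T_{U_1}$ by
\[
\widetilde F_j^2=\max\big(F_j^2,\ \delta|t_j|^2F_*^2\big).
\]
The second entry has $\kappa\ge F_*^2-C\omega_j$. Where it attains the maximum, we have $|t_j|^2\omega_j\le F_j^2\le\delta|t_j|^2F_*^2$, and hence $F_*^2-C\omega_j\ge\omega_j$. So $\kappa(\widetilde F_j)\ge\omega_j$ by \ref{F2}. Therefore the metric
\[
F'=\Big(|t_0|^{1/l}\prod_{j=1}^k\widetilde F_j\Big)^{1/k}
\]
satisfies $\kappa(F')\ge\omega/kl$ and $F'\le F_*$.

For $v\in T_U$, let $F(v)$ be the maximum of $F'$ over the lifts of $v$ to $U_1$. Then $\kappa(F)\ge\omega/kl$ on $U$. A holomorphic map $f:\bD\to X$ with $f(0)\in U$ lifts to $X_1$ through any preimage of $f(0)$. Indeed, it lifts first to the \'etale cover and then to the proper modification. Apply \ref{F1} to the images of these lifts in each $S_j$. We get $F(f'(0))^2\le2$. Now Lemma \ref{lem:norm}(b) proves (i), with $Z\supset\oX\setminus U$.

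\subsection{Proof of (ii)}
Let $\iota$ be as in the statement, so that $\iota(W)$ meets $U$. Some modified cover of $W$ maps to $X_1$ over $\iota$. On a suitable compactification, its log canonical divisor is the pull-back of $K_{\oW}+D_W$ plus an exceptional divisor. Push-forward preserves pseudoeffectivity. So we may assume that $\iota$ factors through $\oX_1$.

Put $d=\dim W$, $K=K_{\oW}+D_W$ and $T=T_{\oW}(-\log D_W)$. Since $t_0|_W\ne0$, it suffices to show that each $K-\ep H_j$ is pseudoeffective, with $\ep>0$ independent of $W$. On $W$, the Higgs field $\theta$ of $E=\bigoplus E_j$ is generically injective, and it is bounded on local sections of $T$.

The following is a form of Zuo's negativity of kernels \cite{Zuo00}.

\begin{claim}\label{cl:ker}
For every coherent subsheaf $\cK\subset T^{\otimes m}$, the line bundle $(\det\cK)^{-1}$ is pseudoeffective. In particular $K$ is pseudoeffective.
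\end{claim}

Indeed, $\theta^{\otimes m}$ sends a local generator of $\det\cK$ to a nonzero section $e$ of an exterior power of $(\End E)^{\otimes m}$ over $W$. Since $\theta\wedge\theta=0$, the Higgs field kills $e$. So $\log\|e\|^2$ is psh by \eqref{eq:b1}. It is bounded above, so it extends across $D_W$. These functions are the local weights of a singular metric on $(\det\cK)^{-1}$. This proves the claim.

\smallskip
\noindent\emph{Case} (I). If $q_j$ is constant on $W$, then $K-\ep H_j=K$ and we are done. Otherwise some $\sigma_i$ pulls back to a nonzero map $T^{\otimes m}\to L^{-1}$. Claim \ref{cl:ker}, applied to its kernel, shows that $md^{m-1}K-L$ is pseudoeffective. Here $m$ and $L$ depend only on $S_j$, and $d\le\dim X$. This gives a uniform $\ep$.

\smallskip
\noindent\emph{Case} (II). For $t>0$ put $g^t=g_j+t\sum_{i\ne j}g_i$. It is induced by $\theta$ from a harmonic metric on $\bigoplus\End E_i$. It is positive definite on a nonempty Zariski open set $W^\circ\subset W$, which we choose independent of $t$ and mapping into $U_1$. As in the claim, the weights $\log\det g^t$ define a closed positive current $\Theta_t\in c_1(K)$.

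Let $w\ne0$ be tangent to $W^\circ$. Take a $g^t$-orthonormal basis $e_1,\dots,e_d$ with $e_1$ proportional to $w$. The curvature term in \eqref{eq:b1} for $\theta_{e_1}\wedge\dots\wedge\theta_{e_d}$ is the sum of the curvature terms of its factors. Hence
\[
\Theta_t(w)\ge\sum_a\|[\theta_w^\dagger,\theta_{e_a}]\|^2\ge\frac{\|[\theta_{j,w}^\dagger,\theta_{j,w}]\|^2}{g^t(w)}\ge c_N\frac{g_j(w)^2}{g^t(w)} .
\]
As $t\to0$, the right side increases to $c_Ng_j(w)$. So a weak limit $\Theta_0\in c_1(K)$ of the $\Theta_t$ is a positive current with $\Theta_0\ge c_Ng_j$ on $W^\circ$.

Add $c_N\varphi$ to the local potentials of $\Theta_0$, with $\varphi$ as in \eqref{eq:phi} for $S_j$. The new potentials are bounded above, and their $\ddc$ is at least $c\,\omega_j$ on $W^\circ$, where $c$ depends only on $S_j$. So they extend to $\oW$, and $K-cH_j$ is pseudoeffective. This completes the proof of Theorem \ref{C}. \qed

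\section{Proof of Theorem \ref{A}}\label{s:A}

\subsection{Ramification at infinity}
We first add to $X$ the boundary divisors along which a cover defined by $\varrho$ cannot ramify. Partial compactifications of this kind are used in \cite{Bru23}.

\begin{lem}\label{lem:ram}
Let $\varrho$ be a complex linear representation of $\pi_1(X)$ with torsion free image $\Gamma$. There is a log pair $(\oX^+,D^+)$ whose interior $X^+$ contains $X$ as a Zariski open set, with the following properties.
\begin{enumerate}[label=\rm(\roman*)]
\item The representation $\varrho$ factors through $\pi_1(X^+)$.
\item For every $m$ there is a finite \'etale cover $X'\to X$, defined by a finite index subgroup of $\Gamma$, with the following property. If $f:\bD\to\oX^+$ is holomorphic, $f(0)\in D^+$, and $f|_{\bD^*}$ lifts to $X'$, then $\ord_0f^*D^+\ge m$.
\end{enumerate}
\end{lem}

\begin{proof}
Start with any log pair $(\oX,D)$ with interior $X$. At a point $x$ lying on exactly the components $D_1,\dots,D_r$, local monodromy is a homomorphism $\bZ^r\to\Gamma$. Its kernel $K_x$ is saturated, so it is cut out by finitely many integral linear forms $\lambda=(\lambda_1,\dots,\lambda_r)$. The kernel is constant along each connected stratum, so finitely many forms suffice for all $x$.

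Let $\pi:\oX^+\to\oX$ be a log resolution, isomorphic over $X$, which makes all the ideals
\[
\cO\Big(-\sum_{\lambda_i>0}\lambda_iD_i\Big)+\cO\Big(\sum_{\lambda_i<0}\lambda_iD_i\Big)
\]
invertible. Let $D^+$ be the union of the components of $\pi^{-1}(D)$ around which $\varrho$ has nontrivial monodromy. Then (i) holds by van Kampen's theorem.

Let $f:\bD\to\oX^+$ satisfy $f(\bD^*)\subset X$ and $y=f(0)\in D^+$. Put $x=\pi(y)$. Let $P_1,\dots,P_s$ be the components of $\pi^{-1}(D)$ through $y$, and put $a_j=(\ord_{P_j}\pi^*D_i)_i\in\bZ^r$. A small loop around $P_j$ has class $a_j$. The image under $f$ of a small circle has class $a=\sum b_ja_j$, where $b_j=\ord_0f^*P_j\ge1$.

In a local ring, a principal ideal generated by two elements is generated by one of them. So for each $\lambda$, the numbers $\lambda(a_j)$ are all nonnegative or all nonpositive. If $a$ were in $K_x$, then every $a_j$ would be in $K_x$, contrary to $y\in D^+$. So the monodromy of $f$ around $0$ is not trivial.

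Up to conjugacy, this monodromy depends only on the stratum of $y$ and on the $b_j$ with $P_j\subset D^+$. So the maps $f$ with $\ord_0f^*D^+<m$ give finitely many nontrivial conjugacy classes of $\Gamma$. By residual finiteness, some normal subgroup of finite index avoids them. It defines $X'$.
\end{proof}

The next lemma is the argument of Mumford and Nadel, with Theorem \ref{C} as input.

\begin{lem}\label{lem:mult}
Let $(\oX,D)$, $Z$ and $F$ be as in Theorem \ref{C}. There is an integer $m$ with the following properties.
\begin{enumerate}[label=\rm(\roman*)]
\item Let $f$ be a nonconstant holomorphic map from a domain of $\bC$ to $\oX$, not contained in $Z$, which meets $D$ only with multiplicities at least $m$. Then $F(f')$ is continuous and \eqref{eq:neg} holds on the whole domain.
\item Let $\oW$ be smooth and projective, and let $\iota:\oW\to\oX$ be generically finite onto its image, with $\iota(\oW)\not\subset Z$. Suppose that $\iota^*D$ has simple normal crossing support $D_W$ and that $\iota^*D\ge mD_W$. Then $\oW$ is of general type.
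\end{enumerate}
\end{lem}

\begin{proof}
Let $\ep$ work for both parts of Theorem \ref{C}. Take $m>1/\ep$ such that $\ep H-D/m$ is ample. In (i), near a point $z_0\in f^{-1}(D)$ we have $F(f')\le C|z-z_0|^{\ep m-1}$, and \ref{F3} applies. In (ii),
\[
K_{\oW}=(K_{\oW}+D_W-\ep\iota^*H)+\iota^*(\ep H-D/m)+(\iota^*D/m-D_W)
\]
is the sum of a pseudoeffective, a big and an effective divisor.
\end{proof}

\subsection{Proofs of Theorem \ref{A} and Corollary \ref{B}}

\begin{proof}[Proof of Theorem \ref{A}]
By \ref{R4} we may assume that $\varrho(\pi_1(X))$ is torsion free. Take $(\oX^+,D^+)$ as in Lemma \ref{lem:ram}. The representation of $\pi_1(X^+)$ is still big and Zariski dense. Apply Theorem \ref{C} to $(\oX^+,D^+)$ to get $Z$ and $F$. Take $m$ from Lemma \ref{lem:mult}, and then $X'$ from Lemma \ref{lem:ram}(ii).

Let $M$ be a smooth projective model of $X'$ and $\nu:M\dashrightarrow\oX^+$ the induced rational map. Choose a nonempty Zariski open set $U\subset M$ which is identified with an open subset of $X'$ lying over $X\setminus Z$.

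Let $V\subset M$ be a positive-dimensional subvariety meeting $U$. Choose a resolution $\oW\to V$ on which $\nu$ induces a morphism $\iota$, such that $\iota^*D^+$ has simple normal crossing support $D_W$. Take a small disc transverse to a component of $D_W$ at a general point. Away from its centre it maps into $U\subset X'$. So $\iota^*D^+\ge mD_W$, and $V$ is of general type by Lemma \ref{lem:mult}(ii). This proves (i).

Let $f:\bD\to M$ be nonconstant, with $f(0)\in U$. Then $\nu\circ f$ extends to a holomorphic map $\bD\to\oX^+$. This map lifts to $X'$ outside a discrete set, so it meets $D^+$ only with multiplicities at least $m$. Lemma \ref{lem:mult}(i) and \ref{F1} give $(\nu^*F)(f'(0))^2\le2$.

On $U$ we have $\kappa(\nu^*F)\ge\ep\nu^*\omega$. Let $H_M$ be an ample divisor on $M$, with a K\"ahler form $\omega_M\in c_1(H_M)$. On a resolution of $\nu$ the divisor $\nu^*H$ is big. So there is a nonzero section $t$ of $l\nu^*H-H_M$ for some $l\geq1$, which we measure with a metric of curvature $l\nu^*\omega-\omega_M$. Shrink $U$ so that $t$ has no zero there. Then $F_M=|t|^{\ep/l}\nu^*F$ satisfies $\kappa(F_M)\ge(\ep/l)\omega_M$ and $F_M\le\nu^*F$.

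Apply Lemma \ref{lem:norm}(b) to the pair $(M,\emptyset)$. It gives a pseudometric on $T_M$ which is negatively curved modulo some $Z'\supset M\setminus U$. Now (ii) and (iii) follow from Lemma \ref{lem:cons}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{B}]
After a finite \'etale cover, the Zariski closure of the image is connected. Its quotient by the radical is semisimple of positive dimension. By Proposition \ref{prop:sha}, a modified cover $X_1$ of $X$ dominates a positive-dimensional variety $S$ that satisfies the hypothesis of Theorem \ref{A}. Let $S'\to S$ be the cover given by that theorem. A component of $X_1\times_SS'$ dominates $S'$ and is birational to a finite \'etale cover of $X$.
\end{proof}

\subsection{The exceptional set}
For a linear representation $\varrho$, consider the curves $C\subset X$ for which the image of $\pi_1(C^{\rm norm})$ under $\varrho$ is virtually solvable. Let $\Sol(\varrho)\subset X$ be the Zariski closure of their union.

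\begin{thm}\label{thm:sol}
Let $\varrho$ be any complex linear representation of $\pi_1(X)$. There is a finite \'etale cover $X'\to X$, defined by a finite index subgroup of the image of $\varrho$, with the following property. For every smooth projective compactification $M$ of $X'$, statements {\rm(i)} and {\rm(ii)} of Theorem \ref{A} hold when $Z'$ is the union of $M\setminus X'$ and the preimage of $\Sol(\varrho)$.
\end{thm}

In particular, if no curve has virtually solvable monodromy, the only exceptional set is the boundary.

\begin{proof}
We may assume that the image of $\varrho$ is torsion free. Take $(\oX^+,D^+)$ as in Lemma \ref{lem:ram}. Call a positive-dimensional subvariety of $\oX^+$ \emph{good} if it meets $X\setminus\Sol(\varrho)$.

Let $V$ be good. Choose a resolution $j:\overline V_1\to V$ such that $D_V=j^{-1}(D^+)$ has simple normal crossings, and let $V_1$ be the interior. Let $G_V$ be the quotient of the Zariski closure of $\varrho(\pi_1(V_1))$ by its radical. The representation $\pi_1(V_1)\to G_V$ is big, for otherwise the curves with virtually solvable monodromy would be Zariski dense in $V$. So Theorem \ref{C} and Lemma \ref{lem:mult} apply to $(\overline V_1,D_V)$. They give an integer $m_V$ and an exceptional set. Let $Z_V\subsetneq V$ be the image of this set, together with the locus over which $j$ is not an isomorphism. Choose $k_V\geq1$ with $j^*D^+\le k_VD_V$.

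If $\oX^+$ is not good, there is nothing to prove. Otherwise start with $V=\oX^+$, and repeat the construction for the good components of each $Z_V$. Dimensions drop, so we obtain a finite family. Every good subvariety lies in some member $V$ of the family and not in $Z_V$. Take $X'$ from Lemma \ref{lem:ram}(ii) with $m=\max k_Vm_V$.

Consider a positive-dimensional subvariety of $M$, or a nonconstant map $f:\bD^*\to M$, which is not contained in $Z'$. The Zariski closure of its image in $\oX^+$ is good. So, after a resolution in the first case, this image lifts to some $\overline V_1$ and is not contained in the exceptional set. The lift meets $D_V$ only with multiplicities at least $m_V$. Statement (i) now follows from Lemma \ref{lem:mult}(ii).

For (ii), Lemmas \ref{lem:mult}(i) and \ref{lem:cons}(i) show that the image of $f$ in $\oX^+$ extends over $0$. The normalization of $\oX^+$ in $X'$ is finite over $\oX^+$. So $f$ extends to this normalization by Riemann's theorem, and hence to the birational model $M$.
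\end{proof}

\subsection{Some examples}

\begin{example}\label{ex:red}
Theorem \ref{A} fails for reductive groups, even when $X$ is of log general type. Let $C$ be a smooth ample curve on an abelian surface $A$. Let $\pi:\oX\to A$ be the blow-up of a point of $C$, and let $D$ be the strict transform of $C$. Then $K_{\oX}+D=\pi^*C$ is big.

The exceptional curve meets $X=\oX\setminus D$ in an affine line, in which a loop around $D$ is contractible. So $\pi_1(X)=\pi_1(A)$, and an embedding of this group in $\bC^*$ is a big reductive representation. Yet every finite \'etale cover of $X$ is birational to an abelian surface.
\end{example}

\begin{example}
Alternative (ii) of Theorem \ref{D} cannot be omitted. Let $X$ be a smooth compact quotient of the bidisc by an irreducible lattice in $\mathrm{PSL}_2(\mathbb R)^2$. The first projection is a big and Zariski dense representation in $\mathrm{PGL}_2(\bC)$. We have $\Omega_X=L_1\oplus L_2$, with $L_1$ nef and $L_1^2=0$. So for $L$ ample, every section of $\Sym^m\Omega_X\otimes L^{-1}$ vanishes on the subbundle $L_1^{-1}\subset T_X$. Hence $\Omega_X$ is not generically ample.
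\end{example}

\end{document}
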